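# The oscillating Dirichlet problem in stationary ergodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We homogenize the Dirichlet problem for symmetric elliptic systems in divergence form when the coefficients and the boundary data are stationary random fields oscillating on the same scale. The medium is only ergodic, the coefficients only measurable, and the domain only Lipschitz. The one further hypothesis concerns flat parts of the boundary and cannot be omitted. We also obtain a two-scale expansion of the Poisson kernel, and prove the existence of half-space correctors and large-scale boundary regularity without any quantitative ergodicity assumption. The main tool is an exact Rellich identity in expectation, which extends Moskow's Riccati equation for periodic boundary layers.

## 1. Introduction

### 1.1 The problem

Let $d\ge2$ and $m\ge1$. Let $(\tau_x)_{x\in\mathbb R^d}$ be a jointly measurable, measure-preserving action on a standard probability space $(\Omega,\mathbb P)$. Let $\mathsf a(\omega)$ be a measurable family of symmetric linear maps of $\mathbb R^{m\times d}$ with $0<\lambda\le\mathsf a\le1$. Put
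$$a(x)=\mathsf a(\tau_x\omega),\qquad L_\varepsilon=-\nabla\cdot a(x/\varepsilon)\nabla,\qquad L=L_1 .$$
When the action is ergodic, $\bar a$ is the homogenized tensor and $\bar L=-\nabla\cdot\bar a\nabla$. We study
$$L_\varepsilon u_\varepsilon=0\ \text{ in }D,\qquad u_\varepsilon(y)=g(y,\tau_{y/\varepsilon}\omega)\ \text{ on }\partial D. \tag{1.1}$$
The data and the coefficients interact in a boundary layer, so the effective boundary value is in general not $\mathbb Eg$. The problem is to prove that an effective boundary value exists and to identify it.

### 1.2 Previous results

**Periodic media.** Gérard-Varet and Masmoudi [GM] homogenized (1.1) for smooth periodic coefficients in smooth uniformly convex domains. The rates were improved in [AKMP, SZ1]. Kim, Lee and Shahgholian [KiLS] treated sufficiently smooth coefficients in $C^{1,\mu}$ domains whose normal is irrational almost everywhere. Expansions of the Poisson kernel in regular domains are due to Avellaneda–Lin [AL2] and Kenig–Lin–Shen [KeLS]. Uniform $L^2$ estimates in Lipschitz domains are due to Kenig–Shen [KS]; see [SZ2] for large-scale versions.

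**Random media.** Feldman, Kim and Souganidis [FKS] treated random data for non-oscillating operators in nondivergence form. For random operators, Bella, Fischer, Josien and Raithel [BFJR1] describe (1.1) as "largely unexplored". They prove decay of the gradient of the boundary layer corrector in a half-space, assuming $d\ge3$, Hölder coefficients and a spectral gap inequality.

Half-space correctors and large-scale $C^{1,\alpha}$ boundary regularity were obtained by Fischer and Raithel [FR]. They assume $\sum_k k\,\delta_{2^k}^{1/3}<\infty$, where $\delta_R$ is the sublinearity modulus of the whole-space correctors. Results in bounded domains, also under quantitative assumptions, are in [WX, BFJR2]. For Hölder quasiperiodic coefficients, Lipschitz estimates without arithmetic conditions are proved in [NWXZ]. Under ergodicity alone, large-scale $C^{1,\alpha}$ regularity was known in the interior [GNO].

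### 1.3 Results

Throughout, $\nu$ is an inner unit normal and $\sigma$ is surface measure. Define the $m\times m$ matrix $\mathsf a_\nu$ by $\mathsf a_\nu p=(\mathsf a(p\otimes\nu))\nu$, and likewise $a_\nu$ and $\bar a_\nu$.

If $Lv=f\in L^2$ in a Lipschitz domain $D$, the *flux* of $v$ is the distribution
$$\langle\mathcal Nv,\varphi\rangle=\int_D f\cdot\varphi-\int_D a\nabla v\cdot\nabla\varphi .$$
Formally $\mathcal Nv=(a\nabla v)\nu$. Fluxes for $L_\varepsilon$ and $\bar L$ are defined in the same way.

Put $H_\nu=\{x\cdot\nu>0\}$, $\ell_\nu(x)=(x\cdot\nu)_+$ and
$$[v]_R=\frac1R\Big(\frac1{|B_R|}\int_{B_R}|v|^2\Big)^{1/2}.$$
Let $\mathcal S_R$ be the space of $v\in H^1(B_R)$ that vanish off $H_\nu$ and solve $Lv=0$ in $H_\nu\cap B_R$. Let $\mathcal S_\infty$ consist of the functions that lie in every $\mathcal S_R$.

**Theorem A (half-spaces).** *Assume ergodicity. For every unit vector $\nu$ there are a random $m\times m$ matrix field $h_\nu$, with columns almost surely in $\mathcal S_\infty$, and a density $\rho_\nu\in L^2(\Omega;\mathbb R^{m\times m})$ with the following properties.*

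*(i) Almost surely, $[h_\nu-\ell_\nu I]_R\to0$ as $R\to\infty$.*

*(ii) For each $\alpha\in(0,1)$ there is an almost surely finite $r_*$ such that, for $r_*\le r\le R$ and $v\in\mathcal S_R$,*
$$\min_{p\in\mathbb R^m}[v-h_\nu p]_r\le C\Big(\frac rR\Big)^\alpha\min_{p\in\mathbb R^m}[v-h_\nu p]_R,\qquad [v]_r\le C[v]_R ,$$
*where $C=C(d,m,\lambda,\alpha)$. Almost surely, every $v\in\mathcal S_\infty$ with $[v]_R=O(R^\beta)$ for some $\beta<1$ has the form $h_\nu p$.*

*(iii) The flux of $h_\nu$ is the function $z\mapsto\rho_\nu(\tau_z\omega)\bar a_\nu$ on $\partial H_\nu$. The map $\nu\mapsto\rho_\nu\in L^2(\Omega)$ is continuous, and*
$$\mathbb E\rho_\nu=I,\qquad \mathbb E\big[\rho_\nu^T\mathsf a_\nu^{-1}\rho_\nu\big]=\bar a_\nu^{-1}. \tag{1.2}$$

Now let $D$ be a bounded Lipschitz domain. For deterministic $f\in L^2(D)$, let $k_\varepsilon[f]$ and $\bar k[f]$ be the fluxes of the $H^1_0(D)$ solutions of $L_\varepsilon v=f$ and $\bar Lv=f$. Write $\rho^\varepsilon(y)=\rho_{\nu(y)}(\tau_{y/\varepsilon}\omega)$.

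**Theorem B (Poisson kernel).**

*(i) Without assuming ergodicity, $\mathbb E\|k_\varepsilon[f]\|_{L^2(\partial D)}^2\le C\|f\|_{L^2(D)}^2$ with $C=C(D,m,\lambda)$. There are random variables $\mathcal M_\varepsilon$ with $\mathbb E\mathcal M_\varepsilon^2\le C$ such that, almost surely, every $H^1(D)$ solution of $L_\varepsilon u=0$ satisfies*
$$\|u\|_{H^1(D')}\le C_{D'}\,\mathcal M_\varepsilon\|u\|_{L^2(\partial D)}\qquad(D'\Subset D). \tag{1.3}$$
*If $m=1$, elliptic measure almost surely has a density $P_\varepsilon(x,\cdot)\in L^2(\partial D)$.*

*(ii) Assume ergodicity. As $\varepsilon\to0$,*
$$\mathbb E\big\|k_\varepsilon[f]-\rho^\varepsilon\bar k[f]\big\|_{L^2(\partial D)}\to0 .$$
*If $m=1$ and $\bar P$ is the Poisson kernel of $\bar L$, then $\mathbb E\|P_\varepsilon(x,\cdot)-\rho^\varepsilon\bar P(x,\cdot)\|_{L^2(\partial D)}\to0$ for every $x\in D$.*

By (1.3), the Dirichlet solution operator extends by continuity to data in $L^2(\partial D)$. This defines the solution of (1.1). For $m=1$ it is the integral of the data against elliptic measure.

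Our hypothesis on flat parts of the boundary is the following.

**(E)** Whenever $\sigma\{y\in\partial D:\nu(y)=e\}>0$, the subgroup $(\tau_z)_{z\perp e}$ is ergodic.

It holds for every medium if $D$ is strictly convex, and for every $D$ if the medium is mixing. For periodic media it is the condition of [KiLS].

**Theorem C (homogenization).** *Assume ergodicity and (E), and let $g\in L^2(\partial D\times\Omega;\mathbb R^m)$. The solution of (1.1) converges in probability in $L^2_{\rm loc}(D)$ to the solution of*
$$\bar L\bar u=0\ \text{ in }D,\qquad \bar u(y)=\bar g(y):=\mathbb E\big[\rho_{\nu(y)}^T\,g(y,\cdot)\big]\ \text{ on }\partial D .$$
*If $m=1$, the convergence is locally uniform in probability. If moreover $g$ is bounded, it holds in $L^p(D\times\Omega)$ for all $p<\infty$.*

**Corollary D.** *Let $m=1$, let $a$ be measurable, symmetric, uniformly elliptic and $\mathbb Z^d$-periodic, and let $g\in C(\partial D\times\mathbb T^d)$. Suppose the normal of the Lipschitz domain $D$ is irrational almost everywhere. Then the solutions with coefficients $a(x/\varepsilon)$ and data $g(y,y/\varepsilon)$ converge locally uniformly to $\bar u$.*

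For symmetric coefficients, Theorem A removes the quantitative hypothesis of [FR]. To my knowledge, Theorem C is the first homogenization theorem for (1.1) with a general random operator. For symmetric scalar equations, Corollary D extends [KiLS] to measurable coefficients and Lipschitz domains. Theorem B(i) fails for individual measurable coefficients, whose elliptic measure can be singular [CFK].

We obtain no rates, and we do not treat nonsymmetric coefficients, which [FR, GM, KiLS] allow. Without symmetry the Poisson kernel need not be locally square integrable, even for layered coefficients [KKPT].

### 1.4 The idea

For smooth periodic scalar $a$, Moskow [M] observed that the half-space problem, lifted to the torus, is the same at every depth. She deduced that its Dirichlet-to-Neumann operator satisfies
$$Na^{-1}N+[G,N]=L_\perp ,$$
where $G$ is the normal derivative and $L_\perp$ the tangential part of $L$. She then characterized the boundary density as the quantity conserved in depth.

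Pairing her equation with a function $\varphi$ and completing the square gives
$$\int_{\mathbb T^d}a^{-1}(N\varphi-aG\varphi)^2=\int_{\mathbb T^d}a|\nabla\varphi|^2 .$$
This is a Rellich identity with no derivative of $a$. Its source is that moving the boundary is the same as shifting the medium, and this requires only stationarity.

Section 3 proves the corresponding identity above a Lipschitz graph. Sections 4 and 5 use it to construct $\rho_\nu$ and to turn weak convergence of fluxes into strong convergence. Section 6 proves a local estimate, and Section 7 treats bounded domains.

## 2. Preliminaries

Constants $C$ never depend on $\varepsilon$ or on the law of the medium. Statements proved for $L$ apply to $L_\varepsilon$ (replace $\tau_x$ by $\tau_{x/\varepsilon}$), to $\bar L$, and in rotated coordinates. Besides standard elliptic estimates, we use three classical facts.

**(F1)** For $b\in L^2(\Omega)$, the map $x\mapsto b\circ\tau_x\in L^2(\Omega)$ is continuous [JKO].

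**(F2)** (Homogenization [PV, JKO].) If the action is ergodic, then $\bar a$ is symmetric, $\lambda\le\bar a\le1$, and the following holds for almost every $\omega$. Let $V$ be bounded and open, $\varepsilon_j\to0$, $v_j\rightharpoonup v$ in $H^1(V)$, and $L_{\varepsilon_j}v_j=f\in L^2(V)$. Then $a(\cdot/\varepsilon_j)\nabla v_j\rightharpoonup\bar a\nabla v$ in $L^2(V)$.

**(F3)** (Wiener's ergodic theorem.) For $b\in L^1(\Omega)$, the averages of $b(\tau_z\omega)$ over $z\in B_R\cap\nu^\perp$ converge almost surely to $\mathbb E[b\mid\mathcal I_\nu]$. Here $\mathcal I_\nu$ is the $\sigma$-field of events invariant under $\nu^\perp$.

For a random function $v$ and $z\in\mathbb R^d$, define
$$v^z(x,\omega)=v(x-z,\tau_z\omega).$$
Since $a^z=a$, this maps solutions in a domain $U$ to solutions in $U+z$ for the same realization of the coefficients.

A *graph domain* is $U=\{x_d>\gamma(x')\}$ with $\gamma$ Lipschitz and $|\nabla\gamma|\le M$. We write its boundary points as $y=(y',\gamma(y'))$ and put
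$$n=(-\nabla\gamma,1)=|n|\nu,\qquad S_s=\{0<x_d-\gamma(x')<s\},\qquad \Gamma=\{z_d>M|z'|\}.$$
Then $U+z\subset U$ for $z\in\Gamma$. We equip $\partial U$ with the measure $dy'=d\sigma/|n|$. A compactly supported $H^1$ function that vanishes off $U$ is an admissible test function in $U$: translate it upward and mollify.

Suppose $Lv=f\in L^2$ in $U$. Testing with $\varphi\min\{1,(x_d-\gamma)_+/s\}$, where $\varphi\in C_c^\infty(\mathbb R^d)$, gives
$$\langle\mathcal Nv,\varphi\rangle=\lim_{s\to0}\int_{\partial U}Y_sn\cdot\varphi\,dy',\qquad Y_s(y)=\frac1s\int_0^s(a\nabla v)(y+te_d)\,dt. \tag{2.1}$$

**Lemma 1.** *Let $v\in H^1_{\rm loc}(\mathbb R^d)$ be random, vanish off $U$, and solve $Lv=f\in L^2$ in $U$. Let $\Sigma=\partial U\cap\{|y'|<R\}$, and suppose*
$$\mathbb E\int_{S_s\cap\{|x'|<R\}}|\nabla v|^2\le Ks\qquad(0<s\le1).$$
*Then $\mathcal Nv$ is a function on $\Sigma$ with $\|\mathcal Nv\|^2_{L^2(\Sigma\times\Omega)}\le K$. As $s\to0$,*
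$$s^{-1}v(y+se_d)\rightharpoonup|n|^{-1}a_\nu^{-1}\mathcal Nv\quad\text{in }L^2(\Sigma\times\Omega).$$

Here $a(y)=\mathsf a(\tau_y\omega)$ is a well-defined element of $L^\infty(\Sigma\times\Omega)$.

*Proof.* Let $X_s(y)=s^{-1}\int_0^s\nabla v(y+te_d)\,dt$. Both $X_s$ and $Y_s$ have squared norm at most $K$ in $L^2(\Sigma\times\Omega)$. Let $(X,Y)$ be a weak limit point as $s\to0$.

By (F1) and Cauchy–Schwarz, $Y_s-aX_s\to0$ in $L^1$, so $Y=aX$. By (2.1), applied to a countable dense set of $\varphi$, we have $\mathcal Nv=Y\nu$. This proves the bound.

For $i<d$,
$$X_s(e_i+\partial_i\gamma\,e_d)=\partial_{y_i}\Big(\frac1s\int_0^sv(y+te_d)\,dt\Big),$$
and the function in parentheses is $O(s)$ in $L^2(\Sigma\times\Omega)$. Hence $X$ annihilates tangent vectors, that is, $X=(Xe_d)\otimes n$. Therefore $\mathcal Nv=|n|a_\nu Xe_d$. This determines $Xe_d$, and $X_se_d=s^{-1}v(y+se_d)$. ∎

## 3. The Rellich identity

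Let $U$ be a graph domain. Let $\mathcal H$ be the Hilbert space of $v\in H^1_{\rm loc}(\mathbb R^d)$ that vanish off $U$ and have $\nabla v\in L^2$, with inner product $(v,w)_a=\int a\nabla v\cdot\nabla w$.

Let $f\in L^2(U)$ be deterministic, of bounded support, and extended by zero. Define $u\in\mathcal H$ by $(u,v)_a=\int f\cdot v$ for all $v\in\mathcal H$. Poincaré's inequality gives $\|\nabla u\|_2\le C\|f\|_2$, where $C$ may depend on $U$ and the support of $f$.

**Proposition 2.** *For $z\in\Gamma$ and $s>0$,*
$$\mathbb E\int|\nabla(u-u^z)|^2\le C|z|\,\|f\|_2^2,\qquad \mathbb E\int_{S_s}|\nabla u|^2\le Cs\|f\|_2^2. \tag{3.1}$$
*The flux $k=\mathcal Nu$ satisfies $\|k\|_{L^2(\partial U\times\Omega)}\le C\|f\|_2$ and*
$$\mathbb E\int_{\partial U}k\cdot a_\nu^{-1}k\,dy'=2\,\mathbb E\int f\cdot\partial_du. \tag{3.2}$$

*Proof.* Since $u^z\in\mathcal H$, we have $(u,u^z)_a=\int f\cdot u^z$. Stationarity gives $\mathbb E\|u^z\|_a^2=\mathbb E\|u\|_a^2=\mathbb E\int f\cdot u$ and $\mathbb Eu^z(x)=\mathbb Eu(x-z)$. Expanding the square,
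$$\mathbb E\|u-u^z\|_a^2=2\int f(x)\cdot\big(\mathbb Eu(x)-\mathbb Eu(x-z)\big)\,dx. \tag{3.3}$$
Since $\|\mathbb Eu-\mathbb Eu(\cdot-z)\|_2\le C|z|\|f\|_2$, the first bound in (3.1) follows. The second follows because $u^{se_d}=0$ on $S_s$. Lemma 1 now applies with $K$ independent of $R$, so its conclusions hold on all of $\partial U$.

Take $z=se_d$. The function $u^z$ solves $Lu^z=f^z$ in $U+z$, and its flux at $y+z$ is $k(y,\tau_z\omega)$. Thus
$$(u^z,\psi)_a=\int f^z\cdot\psi-\int_{\partial U}k(y,\tau_z\omega)\cdot\psi(y+z)\,d\sigma$$
for compactly supported $\psi\in H^1$. This extends to $\psi\in\mathcal H$ by a cutoff, because $\psi/(x_d-\gamma)\in L^2(U)$ by Hardy's inequality and $\psi(\cdot+z)\in L^2(\partial U)$.

Choose $\psi=u-u^z$ and subtract from $(u,\psi)_a=\int f\cdot\psi$:
$$\|u-u^z\|_a^2=\int(f-f^z)\cdot(u-u^z)+\int_{\partial U}k(y,\tau_z\omega)\cdot u(y+z)\,d\sigma .$$
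Take expectations, divide by $s$, and let $s\to0$.

By (3.3), the left side tends to $2\mathbb E\int f\cdot\partial_du$. The first term on the right is bounded by $C\|f-f^z\|_2\|f\|_2$, which tends to zero. In the last term, $k(y,\tau_z\omega)\to k$ strongly by (F1), and $u(y+z)/s\rightharpoonup|n|^{-1}a_\nu^{-1}k$ by Lemma 1. This proves (3.2). ∎

## 4. Profiles in a half-space

In Sections 4 and 5 the action is ergodic. Fix $\nu$ and a radial $\varphi_0\in C_c^\infty(B_1)$ with $\int_{\nu^\perp}\varphi_0\,d\sigma=1$. For $v\in\mathcal S_R$ and $r\le R$, define the averaged flux
$$\Phi_r(v)=r^{1-d}\langle\mathcal Nv,\varphi_0(\cdot/r)\rangle\in\mathbb R^m .$$
The next lemma uses the compactness method of [AL1], with the slope read off from the flux.

**Lemma 3.** *There is $C_0=C_0(d,m,\lambda)$ with the following property. For $\omega$ as in (F2) and $\theta\in(0,1/4]$, there is $R_0<\infty$ such that*
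$$\big[v-\ell_\nu\,\bar a_\nu^{-1}\Phi_{\theta R}(v)\big]_{\theta R}\le C_0\theta\,[v]_R\qquad(R\ge R_0,\ v\in\mathcal S_R). \tag{4.1}$$

*Proof.* Take any $R_j\to\infty$ and $v_j\in\mathcal S_{R_j}$ with $[v_j]_{R_j}=1$. By Caccioppoli's inequality and (F2), a subsequence of $v_j(R_j\cdot)/R_j$ converges to some $\bar v$, weakly in $H^1(B_{3/4})$ and strongly in $L^2(B_{3/4})$. The fields $(a\nabla v_j)(R_j\cdot)$ converge weakly to $\bar a\nabla\bar v$.

The limit vanishes off $H_\nu$ and solves $\bar L\bar v=0$ in $H_\nu\cap B_{3/4}$. Its $C^2$ norm on $H_\nu\cap B_{1/2}$ is therefore at most $C$. With $p=\partial_\nu\bar v(0)$, Taylor's formula gives
$$\lim_j[v_j-\ell_\nu p]_{\theta R_j}\le C\theta,\qquad \lim_j|\Phi_{\theta R_j}(v_j)-\bar a_\nu p|\le C\theta .$$
So for $C_0$ large enough, no such sequence can violate (4.1) for all $j$. ∎

**Definition.** A *profile* in direction $\nu$ is a pair $(W,\kappa)$, where $W\in H^1_{\rm loc}(\mathbb R^d)$ is random and $\kappa\in L^2(\Omega;\mathbb R^m)$, with the following properties.

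- **(P1)** Almost surely $W\in\mathcal S_\infty$, and its flux is $z\mapsto\kappa(\tau_z\omega)$.
- **(P2)** $\mathbb E\int_{B_R}|\nabla W|^2=O(R^{d+1/2})$ as $R\to\infty$.
- **(P3)** $\mathbb E\int_{B_R}|\nabla(W^z-W)|^2=O(R^{d-1/2})$ for each $z$ in a subset of $H_\nu$ that is dense in some ball.

**Lemma 4.** *Every profile satisfies $[W-\ell_\nu\,\bar a_\nu^{-1}\mathbb E\kappa]_R\to0$ almost surely.*

*Proof.* By (P2) and Poincaré's inequality, $\sum_{j\ge0}2^{-j}\mathbb E[W]_{2^j}^2<\infty$. Hence $[W]_R=O(R^{1/2})$ almost surely. By (P1) and (F3), almost surely
$$\bar a_\nu^{-1}\Phi_r(W)\to c:=\bar a_\nu^{-1}\mathbb E[\kappa\mid\mathcal I_\nu].$$

Fix $\theta$ with $C_0\theta^{1/2}\le\frac12$. For all large $r$, (4.1) gives
$$[W]_r\le C(1+|c|)+C_0\theta[W]_{r/\theta}.$$
We iterate this inequality. Since $(C_0\theta)^j[W]_{r\theta^{-j}}\to0$, we find that $[W]_r$ stays bounded as $r\to\infty$. Applying (4.1) again, now with $\theta$ arbitrarily small, yields $[W-\ell_\nu c]_R\to0$.

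It remains to show that $c$ is constant. For fixed $z$, almost surely $[W^z-\ell_\nu\,c\circ\tau_z]_R\to0$. If $z$ is as in (P3), then $W^z-W$ vanishes off $H_\nu$, and Poincaré's inequality gives $\mathbb E[W^z-W]_R^2\to0$. Thus $c\circ\tau_z=c$ almost surely.

By (F1), the $z$ with this property form a closed subgroup of $\mathbb R^d$. It contains a ball, so it is $\mathbb R^d$. By ergodicity, $c=\mathbb Ec=\bar a_\nu^{-1}\mathbb E\kappa$. ∎

## 5. The two-scale limit of the flux

### 5.1 Weak limits are profiles

Let $U$ and $f$ be as in Section 3; constants may now depend on $f$. Let $u_\varepsilon,\bar u\in\mathcal H$ be the solutions for $L_\varepsilon$ and $\bar L$, with fluxes $k_\varepsilon$ and $\bar k$. By (F2), almost surely
$$\nabla u_\varepsilon\rightharpoonup\nabla\bar u,\qquad a(\cdot/\varepsilon)\nabla u_\varepsilon\rightharpoonup\bar a\nabla\bar u\qquad\text{in }L^2(U), \tag{5.1}$$
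with deterministic bounds on the norms.

We use a boundary version of stochastic unfolding [BMW, NV]. For $y\in\partial U$ put
$$\kappa_\varepsilon(y,\omega)=k_\varepsilon(y,\tau_{-y/\varepsilon}\omega),\qquad W_\varepsilon(y;x,\omega)=\varepsilon^{-1}u_\varepsilon(y+\varepsilon x,\tau_{-y/\varepsilon}\omega).$$

**Proposition 5.** *Every sequence $\varepsilon\to0$ has a subsequence along which $\kappa_\varepsilon\rightharpoonup\kappa$ in $L^2(\partial U\times\Omega)$ and $W_\varepsilon\rightharpoonup W$ in $L^2(\partial U\times\Omega;H^1(B_R))$ for every $R$. For $R>0$ and $z\in\Gamma$,*
$$\int_{\partial U}\mathbb E\int_{B_R}|\nabla W|^2\le CR^d,\qquad \int_{\partial U}\mathbb E\int_{B_R}|\nabla(W^z-W)|^2\le C|z|R^{d-1}. \tag{5.2}$$
*For almost every $y$, the pair $(W(y),\kappa(y))$ is a profile in direction $\nu(y)$, and $\mathbb E\kappa(y)=\bar k(y)$.*

*Proof.* **Bounds.** For any random function $\Psi\ge0$, Fubini's theorem and the invariance of $\mathbb P$ give
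$$\int_{\partial U}\mathbb E\int_{B_R}\Psi(y+\varepsilon x,\tau_{-y/\varepsilon}\omega)\,dx\,dy'\le\frac{CR^{d-1}}{\varepsilon}\,\mathbb E\int_{\{|x_d-\gamma(x')|<(1+M)\varepsilon R\}}\Psi .$$
Take $\Psi=|\nabla u_\varepsilon|^2$, and then $\Psi=|\nabla u_\varepsilon(\cdot-\varepsilon z,\tau_z\omega)-\nabla u_\varepsilon|^2$. By (3.1), we obtain (5.2) for $W_\varepsilon$.

Each $W_\varepsilon$ vanishes on the cone $-\Gamma$, so Poincaré's inequality controls its $L^2(B_R)$ norm. Also $\|\kappa_\varepsilon\|_2=\|k_\varepsilon\|_2\le C$. Weak limits therefore exist and satisfy (5.2).

Sum the two bounds in (5.2) over $R=2^j$, $j\ge0$, with weights $R^{-d-1/2}$ and $R^{-d+1/2}$ respectively. This gives (P2), and (P3) for $z\in\Gamma\cap\mathbb Q^d\subset H_{\nu(y)}$, for almost every $y$.

**The equation.** The function $W_\varepsilon(y)$ vanishes off $(U-y)/\varepsilon$. At points of differentiability of $\gamma$, the indicator of this set converges almost everywhere to that of $H_{\nu(y)}$. So $W(y)$ vanishes off $H_{\nu(y)}$.

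For $\xi\in\mathbb R^{d-1}$ put
$$Z_\varepsilon=\Big(\xi,\frac{\gamma(y'+\varepsilon\xi)-\gamma(y')}{\varepsilon}\Big),\qquad Z=(\xi,\nabla\gamma(y')\cdot\xi).$$
Then $Z_\varepsilon\to Z$ for almost every $y'$. We regard functions on $\partial U$ as functions of $y'$. For $\varphi\in C_c^\infty(\mathbb R^d)$, the definition of $k_\varepsilon$ rescales to
$$\int a\nabla W_\varepsilon\cdot\nabla\varphi\,dx=\varepsilon\int f(y+\varepsilon x)\cdot\varphi\,dx-\int_{\mathbb R^{d-1}}(|n|\kappa_\varepsilon)(y'+\varepsilon\xi,\tau_{Z_\varepsilon}\omega)\cdot\varphi(Z_\varepsilon)\,d\xi .$$
The first term on the right is $O(\varepsilon^{1/2})$ in $L^2(\partial U)$, by the inequality above with $\Psi=|f|^2$.

For fixed $\xi$, the operators $T_\varepsilon b=b(y'+\varepsilon\xi,\tau_{Z_\varepsilon}\omega)$ are unitary on $L^2(\partial U\times\Omega)$. They converge strongly to the unitary operator $Tb=b(y',\tau_Z\omega)$. Indeed, it suffices to check this on products $b_1(y')b_2(\omega)$, where it follows from (F1) and dominated convergence. The adjoints then converge strongly too, so $T_\varepsilon(|n|\kappa_\varepsilon)\rightharpoonup T(|n|\kappa)$.

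Moreover $\varphi(Z_\varepsilon)\to\varphi(Z)$ boundedly, and only a bounded set of $\xi$ contributes. Passing to the weak limit,
$$\int a\nabla W(y)\cdot\nabla\varphi\,dx=-\int_{\nu(y)^\perp}\kappa(y,\tau_z\omega)\cdot\varphi(z)\,d\sigma(z).$$
Using a countable dense set of $\varphi$, we obtain (P1) for almost every $y$.

**The mean.** We have $\mathbb E\kappa_\varepsilon=\mathbb Ek_\varepsilon$. By (5.1) and dominated convergence, this tends to $\bar k$ in distributions. ∎

### 5.2 Construction of $h_\nu$ and proof of Theorem A(i), (ii)

Take $U=H_\nu$, so that $\Gamma=H_\nu$. Let $\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$, let $p\in\mathbb R^m$, and let $f=\bar L(\zeta\ell_\nu p)$ in $H_\nu$. Then $\bar u=\zeta\ell_\nu p$, and $\bar k=\bar a_\nu p$ on $B_1\cap\partial H_\nu$.

Average the pair $(W(y),\kappa(y))$ of Proposition 5 over $y\in B_1\cap\partial H_\nu$. By (5.2), the result is a profile with mean flux $\bar a_\nu p$. Doing this for a basis of vectors $p$ defines $h_\nu$ and $\rho_\nu$ such that $(h_\nu p,\rho_\nu\bar a_\nu p)$ is a profile for each $p$, and $\mathbb E\rho_\nu=I$. Uniformly in $\nu$, $R>0$ and $z\in H_\nu$,
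$$\mathbb E|\rho_\nu|^2\le C,\qquad \mathbb E\int_{B_R}|\nabla h_\nu|^2\le CR^d,\qquad \mathbb E\int_{B_R}|\nabla(h_\nu^z-h_\nu)|^2\le C|z|R^{d-1}. \tag{5.3}$$
Lemma 4 proves (i).

For (ii), choose $\theta$ with $2C_0\theta\le\theta^\alpha$. Caccioppoli's inequality gives $|\Phi_{\theta R}(v)|\le C_\theta[v]_R$. So by (i) and (4.1), for all large $R$ and all $v\in\mathcal S_R$,
$$\min_p[v-h_\nu p]_{\theta R}\le\theta^\alpha[v]_R .$$
Apply this to $v-h_\nu p_R$, where $p_R$ is the minimizer at scale $R$, and iterate. This proves the first estimate.

By (i), $[h_\nu p]_r$ is comparable to $|p|$ for large $r$. Hence $|p_R|\le C[v]_R$ and $|p_{\theta^{j+1}R}-p_{\theta^jR}|\le C\theta^{j\alpha}[v]_R$ as long as the radii are large. Summing proves the second estimate. The Liouville statement follows by taking $\alpha>\beta$ and letting $R\to\infty$.

By Lemma 4 and the Liouville statement, every profile in direction $\nu$ has $W=h_\nu\bar a_\nu^{-1}\mathbb E\kappa$. Comparing fluxes,
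$$\kappa=\rho_\nu\,\mathbb E\kappa\qquad\text{for every profile }(W,\kappa). \tag{5.4}$$
This is the analogue of the uniqueness of the conserved density in [M].

It implies that $\nu\mapsto\rho_\nu$ is weakly continuous. Indeed, let $\nu_j\to\nu$. By (5.3), a subsequence of $(h_{\nu_j}p,\rho_{\nu_j}\bar a_{\nu_j}p)$ has a weak limit $(W,\kappa)$ satisfying (P2) and (P3). Property (P1) passes to the limit by (F1), after writing $\nu_j^\perp=O_j\nu^\perp$ with rotations $O_j\to I$. Since $\mathbb E\kappa=\bar a_\nu p$, (5.4) gives $\kappa=\rho_\nu\bar a_\nu p$. In particular, $\rho_\nu(\omega)$ has a jointly measurable version.

### 5.3 The second moment of the density

**Lemma 6.** *As symmetric matrices, $\mathbb E[\rho_\nu^T\mathsf a_\nu^{-1}\rho_\nu]\ge\bar a_\nu^{-1}$.*

*Proof.* Take $\nu=e_d$. Put $v=h_\nu p$, $\kappa=\rho_\nu\bar a_\nu p$ and $v_s=v^{se_d}$.

Call $\psi$ *tangentially stationary* if $\psi^z=\psi$ almost surely for each $z\perp e_d$. By Theorem A(i) and (ii), $v$ is tangentially stationary, and hence so is each $v_s$. With $Q=(0,1)^{d-1}$, define
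$$\mathcal B(\phi,\psi)=\mathbb E\int_{Q\times\mathbb R}a\nabla\phi\cdot\nabla\psi,\qquad b_s(\psi)=\mathbb E\int_Q\kappa(\tau_{(x',s)}\omega)\cdot\psi(x',s)\,dx' .$$
Tangential stationarity and (5.3) give, for all $s>0$,
$$\mathbb E\int_{Q\times(0,s)}|\nabla v|^2\le Cs,\qquad \mathcal E(s):=\mathcal B(v-v_s,v-v_s)\le Cs .$$

Let $\psi$ be tangentially stationary, vanish for $x_d<0$, and satisfy $\mathcal B(\psi,\psi)<\infty$. Suppose first that $\psi$ also vanishes above a fixed height. Test the equation for $v_s$ with $\eta(x')\psi$, where $\eta\in C_c^\infty$ has integral one. The term containing $\nabla\eta$ has zero expectation by stationarity, so $\mathcal B(v_s,\psi)=-b_s(\psi)$. Therefore
$$\mathcal B(v_r-v_s,\psi)=b_s(\psi)-b_r(\psi)\qquad(0\le r<s). \tag{5.5}$$
Since $v_r-v_s$ has finite energy, a cutoff in $x_d$ and Hardy's inequality remove the restriction on the height.

By (5.5), the increments of $s\mapsto v_s$ over nonoverlapping intervals are $\mathcal B$-orthogonal, and $\mathcal E(s)=b_s(v)$. The energy of $v_r-v_s$ is $\mathcal E(s-r)$. Thus $\mathcal E(s)=j\,\mathcal E(s/j)=j\,b_{s/j}(v)$ for every integer $j\ge1$. Let $j\to\infty$ and use Lemma 1 and (F1):
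$$\mathcal E(s)=s\,\mathbb E[\kappa\cdot\mathsf a_\nu^{-1}\kappa].$$

On the other hand, $v_s=0$ for $x_d<s$. With $\tilde v_s=v(s\cdot)/s$, this gives
$$\frac{\mathcal E(s)}s\ge\mathbb E\int_{(0,1)^d}a(sx)\nabla\tilde v_s\cdot\nabla\tilde v_s\,dx .$$
As $s\to\infty$, almost surely $\tilde v_s\to\ell_\nu p$ strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. For $\eta\in C_c^\infty((0,1)^d)$ with $0\le\eta\le1$, the equation and (F2) give
$$\int\eta\,a(s\cdot)\nabla\tilde v_s\cdot\nabla\tilde v_s=-\int a(s\cdot)\nabla\tilde v_s\cdot(\tilde v_s\otimes\nabla\eta)\longrightarrow(\bar a_\nu p\cdot p)\int\eta .$$
Fatou's lemma and $\eta\uparrow1$ yield $\mathbb E[\kappa\cdot\mathsf a_\nu^{-1}\kappa]\ge\bar a_\nu p\cdot p$, which is the claim. ∎

**Proposition 7.** *In the setting of Section 5.1, $k_\varepsilon-\rho^\varepsilon\bar k\to0$ in $L^2(\partial U\times\Omega)$.*

*Proof.* By Proposition 5 and (5.4), the whole family $\kappa_\varepsilon$ converges weakly to $\kappa(y,\omega)=\rho_{\nu(y)}(\omega)\bar k(y)$. Consider the equivalent Hilbert norm
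$$\|b\|_*^2=\mathbb E\int_{\partial U}b\cdot\mathsf a_{\nu(y)}^{-1}b\,dy' .$$
Apply (3.2) to $L_\varepsilon$, then (5.1), then (3.2) to $\bar L$, and finally Lemma 6:
$$\|\kappa_\varepsilon\|_*^2=2\,\mathbb E\int f\cdot\partial_du_\varepsilon\longrightarrow2\int f\cdot\partial_d\bar u=\int_{\partial U}\bar k\cdot\bar a_\nu^{-1}\bar k\,dy'\le\|\kappa\|_*^2. \tag{5.6}$$
By weak lower semicontinuity, equality holds in (5.6), and $\kappa_\varepsilon\to\kappa$ strongly. Undoing the measure-preserving change of variables proves the proposition. ∎

**Proof of Theorem A(iii).** Use the half-space and the function $f$ of Section 5.2. Equality in (5.6) forces equality in Lemma 6 on the vector $\bar k(y)$ for almost every $y$, and so on the vector $\bar a_\nu p$. Since $p$ is arbitrary, (1.2) follows.

The matrices $\mathsf a_\nu^{-1}$ depend continuously on $\nu$, uniformly in $\omega$. So (1.2) upgrades the weak continuity of $\nu\mapsto\rho_\nu$ to strong continuity. ∎

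## 6. A local Rellich estimate

A bounded domain cannot be translated into itself. To localize, we need an estimate that holds for all local solutions at once.

For a bounded open set $O$, let $H^{-d}(O)$ be the dual of $H_0^d(O)$, and let $(f_i)$ be an orthonormal basis of $H_0^d(O)$. Point evaluations are uniformly bounded on $H_0^d(O)$, so $\sum_i|f_i(x)|^2\le C$. Thus
$$\sum_i\|f_i\|_2^2<\infty,\qquad \|w\|_{H^{-d}(O)}^2=\sum_i\langle w,f_i\rangle^2. \tag{6.1}$$

**Lemma 8.** *Let $O'\Subset O$ and $w\in H^1(O)$. Suppose $\int a\nabla w\cdot\nabla(\eta^2w)=0$ for all $\eta\in C_c^\infty(O)$. Then $\|w\|_{H^1(O')}\le C\|w\|_{H^{-d}(O)}$.*

*Proof.* The hypothesis gives Caccioppoli's inequality $\|\nabla(\eta w)\|_2\le C\|w\otimes\nabla\eta\|_2$.

Let $O_t$ be the $t$-neighbourhood of $O'$, and choose $t_0\le1$ with $O_{2t_0}\Subset O$. For $t_0\le s<t\le2t_0$, take a standard cutoff $\eta$ between $O_s$ and $O_t$. By the Fourier transform, for $0<\delta\le1$,
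$$\|\eta w\|_2\le\delta\|\nabla(\eta w)\|_2+C\delta^{-d}\|\eta w\|_{H^{-d}(\mathbb R^d)}.$$
Taking $\delta$ to be a small multiple of $t-s$, we obtain
$$\|w\|_{L^2(O_s)}\le\tfrac12\|w\|_{L^2(O_t)}+C(t-s)^{-2d}\|w\|_{H^{-d}(O)}.$$
Iterate along the radii $t_0(2-\vartheta^j)$, where $\vartheta<1$ and $\vartheta^{2d}>\frac12$. This bounds $\|w\|_{L^2(O_{t_0})}$. Caccioppoli's inequality finishes the proof. ∎

Let $U$ be a graph domain and $U_t=U+te_d$. The balls in this section have a common, arbitrary centre. The next lemma is deterministic. Its last step is a trace argument, in the spirit of the dimension counts in [Li].

**Lemma 9.** *Let $s>0$. For $j=0,\dots,J$, let $v_j\in H^1(B_7)$ vanish off $U_{js}$, solve $Lv_j=0$ in $U_{js}\cap B_7$, and satisfy $\|v_j\|_{L^2(B_7)}\le1$. Then*
$$\sum_{j=0}^J\int_{B_2\setminus U_{(j+1)s}}|\nabla v_j|^2\le C(d,m,\lambda).$$

*Proof.* Put $A_j=B_2\setminus U_{(j+1)s}$ and $\beta_j=\|\nabla v_j\|_{L^2(A_j)}$. Let $V_j$ be the space of functions in $H_0^1(B_7)$ that vanish off $U_{js}$. Define $w_j\in V_j$ by
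$$(w_j,\psi)_a=\int_{A_j}\nabla v_j\cdot\nabla\psi\qquad(\psi\in V_j). \tag{6.2}$$
Then $\|w_j\|_a\le C\beta_j$. If $l>j$, then $w_l\in V_j$ and $\nabla w_l=0$ on $A_j$. So the $w_j$ are mutually orthogonal for $(\cdot,\cdot)_a$.

Let $\zeta\in C_c^\infty(B_5)$ equal $1$ on $B_4$. Use $\psi=\zeta v_j$ in (6.2), and subtract the identity $(v_j,\zeta w_j)_a=0$. By the symmetry of $a$ and Caccioppoli's inequality for $v_j$,
$$\beta_j^2=\int a\nabla w_j\cdot(v_j\otimes\nabla\zeta)-\int a\nabla v_j\cdot(w_j\otimes\nabla\zeta)\le C\|w_j\|_{H^1(B_5\setminus\overline{B_4})}.$$

By (6.2), $w_j$ satisfies the hypothesis of Lemma 8 in $O=B_7\setminus\overline{B_2}$. Hence $\beta_j^2\le C\|w_j\|_{H^{-d}(O)}$. Discard the indices with $w_j=0$, for which $\beta_j=0$, and put $\hat w_j=w_j/\|w_j\|_a$. Then $\beta_j\le C\|\hat w_j\|_{H^{-d}(O)}$.

The functional $\psi\mapsto\int\psi\cdot f_i$ has norm at most $C\|f_i\|_2$ on $H_0^1(B_7)$. Bessel's inequality and (6.1) give
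$$\sum_j\beta_j^2\le C\sum_i\sum_j\Big(\int\hat w_j\cdot f_i\Big)^2\le C\sum_i\|f_i\|_2^2\le C .\qquad∎$$

**Proposition 10.** *Without assuming ergodicity, there is a random variable $\mathcal C$ with $\mathbb E\mathcal C\le C(d,m,\lambda,M)$ and the following property. If $v\in H^1(B_8)$ vanishes off $U$ and solves $Lv=0$ in $U\cap B_8$, then*
$$\int_{\partial U\cap B_1}|\mathcal Nv|^2\,d\sigma\le\mathcal C\int_{B_8}|v|^2 .$$

*Proof.* Let $\Theta_s(\omega)$ be the supremum of $\int_{S_s\cap B_1}|\nabla v|^2$ over all such $v$ with $\|v\|_{L^2(B_8)}\le1$. It is measurable, since it suffices to use normalized solutions with boundary values in a countable dense set.

Let $s=1/J$ and $0\le j<J$. If $v$ is admissible for the medium $\tau_{jse_d}\omega$, then $v(\cdot-jse_d)$ is an admissible $v_j$ in Lemma 9 for the medium $\omega$. Also $(S_s\cap B_1)+jse_d\subset A_j$. Hence
$$\sum_{j=0}^{J-1}\Theta_{s}(\tau_{jse_d}\omega)\le C,\qquad\text{and so}\qquad J\,\mathbb E\Theta_{1/J}\le C .$$
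By (2.1) and Cauchy–Schwarz, the asserted inequality holds with $\mathcal C=C\liminf_{J\to\infty}J\Theta_{1/J}$. Fatou's lemma bounds its expectation. ∎

## 7. Bounded domains

### Proof of Theorem B

Cover $\partial D$ by finitely many balls $B_r$ such that $D\cap B_{9r}=U\cap B_{9r}$ for a rotated graph domain $U$. Fix one of them. Let $v_\varepsilon\in H_0^1(D)$ solve $L_\varepsilon v_\varepsilon=f$, and extend it by zero.

Let $\tilde f\in L^2(U)$ be deterministic, supported in $B_{9r}$, equal to $f$ on $D\cap B_{8r}$, and such that $\|\tilde f\|_2\le C\|f\|_2$. Let $\tilde v_\varepsilon$ be the corresponding solution in $U$, with flux $\tilde k_\varepsilon$. Proposition 10, rescaled, applies to $v_\varepsilon-\tilde v_\varepsilon$:
$$\|k_\varepsilon[f]-\tilde k_\varepsilon\|_{L^2(\partial D\cap B_r)}^2\le\mathcal C_\varepsilon\|v_\varepsilon-\tilde v_\varepsilon\|_{L^2(B_{8r})}^2,\qquad\mathbb E\mathcal C_\varepsilon\le C. \tag{7.1}$$
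The last norm is at most $C\|f\|_2$ for every $\omega$.

**(i)** Choose $\tilde f=f\mathbf 1_{B_{8r}}$. Proposition 2 and (7.1) give the bound on $k_\varepsilon[f]$.

Take the basis $(f_i)$ of (6.1) for $O=D$, and put
$$\mathcal M_\varepsilon^2=\sum_i\|k_\varepsilon[f_i]\|_{L^2(\partial D)}^2 .$$
Then $\mathbb E\mathcal M_\varepsilon^2\le C$. If $u\in H^1(D)$ solves $L_\varepsilon u=0$, the definition of the flux and the symmetry of $a$ give
$$\langle u,f_i\rangle=\int_{\partial D}u\cdot k_\varepsilon[f_i]\,d\sigma. \tag{7.2}$$
Thus $\|u\|_{H^{-d}(D)}\le\mathcal M_\varepsilon\|u\|_{L^2(\partial D)}$, and Lemma 8 gives (1.3). By continuity, solutions with $L^2$ data belong to $H^{-d}(D)$ and satisfy (1.3) and (7.2).

Let $m=1$. By (1.3) and the De Giorgi–Nash estimate, $u(x)$ is a bounded functional of the data in $L^2(\partial D)$. This gives $P_\varepsilon(x,\cdot)\in L^2(\partial D)$. It also gives, for some $\beta>0$ and for $x,\tilde x$ in a compact subset of $D$,
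$$\|P_\varepsilon(x,\cdot)-P_\varepsilon(\tilde x,\cdot)\|_{L^2(\partial D)}\le C\mathcal M_\varepsilon|x-\tilde x|^\beta. \tag{7.3}$$

**(ii)** Let $\bar v\in H_0^1(D)$ solve $\bar L\bar v=f$. Take $\zeta\in C_c^\infty(B_{9r})$ equal to $1$ on $B_{8r}$, and choose $\tilde f=\bar L(\zeta\bar v)$ in $U$. This function is in $L^2$ because $\bar a$ is constant.

The homogenized solution in $U$ is $\zeta\bar v$, whose flux on $\partial D\cap B_r$ is $\bar k[f]$. By (F2), $v_\varepsilon-\tilde v_\varepsilon\to0$ in $L^2(B_{8r})$ almost surely. By (7.1), Cauchy–Schwarz and dominated convergence,
$$\mathbb E\|k_\varepsilon[f]-\tilde k_\varepsilon\|_{L^2(\partial D\cap B_r)}\to0 .$$
Proposition 7, applied to $\tilde k_\varepsilon$, proves the first assertion.

If $m=1$, let $f$ be a smooth probability density supported in $B_\delta(x)$. Then $k_\varepsilon[f]=\int f(\tilde x)P_\varepsilon(\tilde x,\cdot)\,d\tilde x$. Use (7.3), its analogue for $\bar P$, and the bound $\mathbb E|\rho_\nu|^2\le C$:
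$$\limsup_{\varepsilon\to0}\mathbb E\|P_\varepsilon(x,\cdot)-\rho^\varepsilon\bar P(x,\cdot)\|_{L^2(\partial D)}\le C\delta^\beta .$$
Now let $\delta\to0$. ∎

### Proof of Theorem C

Condition (E) is used only in the following lemma.

**Lemma 11.** *Assume ergodicity and (E). For $F\in L^1(\partial D\times\Omega)$,*
$$\int_{\partial D}F(y,\tau_{y/\varepsilon}\omega)\,d\sigma\to\int_{\partial D}\mathbb EF(y,\cdot)\,d\sigma\quad\text{in }L^1(\Omega).$$

*Proof.* Both sides are linear contractions from $L^1(\partial D\times\Omega)$ to $L^1(\Omega)$. So it suffices to treat $F=\phi(y)b(\omega)$ with $\phi$ and $b$ bounded and $\mathbb Eb=0$. If $\mu$ is the spectral measure of $b$, then
$$\mathbb E\Big|\int_{\partial D}\phi(y)\,b(\tau_{y/\varepsilon}\omega)\,d\sigma\Big|^2=\int_{\mathbb R^d}\Big|\int_{\partial D}\phi(y)e^{i\xi\cdot y/\varepsilon}d\sigma\Big|^2d\mu(\xi).$$

There are at most countably many $e$ with $\sigma\{\nu=e\}>0$. The spectral subspace of the line $\mathbb Re$ consists of the functions invariant under $e^\perp$. So (E) gives $\mu(\mathbb Re)=0$ for each such $e$, and ergodicity gives $\mu(\{0\})=0$.

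For every other $\xi$, the function $y\mapsto\xi\cdot y$ has nonzero tangential gradient almost everywhere on $\partial D$. By the coarea formula, it pushes $\phi\,d\sigma$ forward to an absolutely continuous measure on $\mathbb R$. The inner integral therefore tends to zero by the Riemann–Lebesgue lemma. Dominated convergence finishes the proof. ∎

Put $g_\varepsilon(y)=g(y,\tau_{y/\varepsilon}\omega)$, so that $\mathbb E\|g_\varepsilon\|_{L^2(\partial D)}^2=\|g\|_2^2$. By (7.2) and Theorem B(ii),
$$\langle u_\varepsilon,f_i\rangle-\int_{\partial D}g_\varepsilon\cdot\rho^\varepsilon\bar k[f_i]\,d\sigma\to0\quad\text{in probability}.$$
Apply Lemma 11 to $F=g\cdot\rho_{\nu(y)}\bar k[f_i]$, which is integrable by (5.3). We obtain
$$\langle u_\varepsilon,f_i\rangle\to\int_{\partial D}\bar g\cdot\bar k[f_i]\,d\sigma=\langle\bar u,f_i\rangle\quad\text{in probability}.$$
Here $\bar g\in L^2(\partial D)$, again by (5.3).

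By (7.2) and Theorem B(i), uniformly in $\varepsilon$,
$$\mathbb E\Big(\sum_{i>J}\langle u_\varepsilon,f_i\rangle^2\Big)^{1/2}\le C\|g\|_2\Big(\sum_{i>J}\|f_i\|_2^2\Big)^{1/2}.$$
Hence $u_\varepsilon\to\bar u$ in $H^{-d}(D)$ in probability. By (1.3), $\mathbb E\|u_\varepsilon\|_{H^1(D')}$ is bounded for each $D'\Subset D$. Interpolation gives convergence in probability in $L^2_{\rm loc}(D)$.

If $m=1$, the interior Hölder estimate upgrades this to locally uniform convergence in probability. If $g$ is also bounded, then $|u_\varepsilon|\le\|g\|_\infty$, and convergence in $L^p(D\times\Omega)$ follows. ∎

**Condition (E) cannot be omitted.** Suppose $\partial D$ has a face in the plane $\{y\cdot e=c\}$, and $b$ is a nonconstant bounded random variable invariant under $e^\perp$. Take $g=b(\omega)\phi(y)$, with $\phi\ne0$ Lipschitz and supported in that face. Then $u_\varepsilon=b(\tau_{ce/\varepsilon}\omega)\,v_\varepsilon$, where $v_\varepsilon$ is the solution with data $\phi$. Since $v_\varepsilon$ has a nonzero deterministic limit, $u_\varepsilon$ has no deterministic limit.

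### Proof of Corollary D

Take $\Omega=\mathbb T^d$ and $\tau_x\omega=\omega+x$. The subgroup $e^\perp$ is ergodic exactly when $e$ is irrational, so (E) holds. We must pass from convergence in probability to convergence at $\omega=0$.

Extend $g$ to a bounded, uniformly continuous function on $\mathbb R^d\times\mathbb T^d$. For $|\omega|\le\delta$ and $\varepsilon\le1$, put $v_\omega(x)=u_\varepsilon(x-\varepsilon\omega,\omega)$. This function solves the equation with coefficients $a(x/\varepsilon)$ in $D+\varepsilon\omega$, with boundary values $g(x-\varepsilon\omega,x/\varepsilon)$.

For a solution $v$ with continuous data $\phi$ in a Lipschitz domain, the maximum principle and the boundary Hölder estimate [GT, §8.10] give
$$|v(x)-\phi(y)|\le C\big(|x-y|/r\big)^\beta\|\phi\|_\infty+\operatorname{osc}_{B_r(y)}\phi$$
for boundary points $y$ and $|x-y|\le r\le r_0$. Take $r=\varepsilon\sqrt\delta$. Within distance $\varepsilon\delta$ of $\partial D+\varepsilon\omega$ we obtain
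$$|v_\omega(x)-g(x,x/\varepsilon)|\le\eta(\delta),$$
where $\eta(\delta)\to0$ as $\delta\to0$, independently of $\varepsilon$ and $\omega$.

Every boundary point of $D\cap(D+\varepsilon\omega)$ lies within $\varepsilon\delta$ of both $\partial D$ and $\partial D+\varepsilon\omega$. The maximum principle therefore gives $|v_0-v_\omega|\le2\eta(\delta)$ on this intersection.

By Theorem C, there are $\omega_\varepsilon$ with $|\omega_\varepsilon|\le\delta$ such that $v_{\omega_\varepsilon}\to\bar u$ uniformly on a given compact set $K\subset D$. Thus $\limsup_{\varepsilon\to0}\sup_K|u_\varepsilon(\cdot,0)-\bar u|\le2\eta(\delta)$. Let $\delta\to0$. ∎
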